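\documentclass[11pt,leqno]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\title{Secondary invariants of the Johnson filtration beyond the Casson invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{maincorollary}[maintheorem]{Main Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\one{\mathbf{1}}
\newcommand\bp{\mathbf{p}}
\newcommand\bt{\mathbf{t}}
\newcommand\fl{\mathfrak{l}}
\newcommand\fu{\mathfrak{u}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fm{\mathfrak{m}}
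\newcommand\fj{\mathfrak{j}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fT{\mathfrak{T}}
\newcommand\cD{\mathcal{D}}
\newcommand\cH{\mathcal{H}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\Mod{\mathit{Mod}_{g,1}}
\def\co{\colon\thinspace}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\maketitle

\begin{abstract}
The core of the Casson invariant is a conjugation-invariant homomorphism that is nonzero on every term of the Johnson filtration of the mapping class group.
We show that the number of independent homomorphisms with this property tends to infinity with the genus.
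More precisely, for each even $n\geq 4$ and each large $g$ with $g+n/2$ odd, the Johnson homomorphism on the Torelli Lie algebra has a trivial representation among the minimal generators of its kernel in degree $2(n^2-1)g-4$.
So the degrees of the defining relations of the Johnson image have no bound that is linear in the genus.

The relations come from the homology of Littlewood complexes.
We detect them by renormalizing a Berezin integral attached to the Lie superalgebra $\mathfrak{psq}(n)$.
\end{abstract}

\section{Introduction}\label{se:introduction}
Let $\Sigma$ be a compact oriented surface of genus $g\geq 6$ with one boundary component, and let $\Mod$ be its mapping class group.
Write $\pi=\pi_1(\Sigma)$ and $H=H_1(\Sigma;\Q)$.
We index lower central series so that $\gamma_1\pi=\pi$.
The \emph{Johnson filtration} consists of the kernels $I(k)$ of the actions of $\Mod$ on the groups $\pi/\gamma_k\pi$, and $I=I(2)$ is the Torelli group.

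There are two graded Lie algebras attached to $I$, with graded pieces
\[\mathfrak t_d=(\gamma_dI/\gamma_{d+1}I)\otimes\Q\quad\text{and}\quad \fm_d=(I(d+1)/I(d+2))\otimes\Q.\]
Both are representations of $\Sp(H)$.
The homomorphisms of Johnson~\cite{Johnson} and Morita~\cite{Morita93} embed $\fm$ in the Lie algebra $\mathfrak h$ of symplectic derivations of the free Lie algebra on $H$, so $\fm$ is called the \emph{Johnson image}.
Hain~\cite{Hain97} proved that $\mathfrak t\to\fm$ is onto and that its kernel in degree $2$ is a central line.
He also proved that the quotient $\fu$ of $\mathfrak t$ by this line is generated by $\fu_1=\Lambda^3H$ subject to quadratic relations.
We set
\[\fj=\ker(\fu\to\fm).\]
This ideal vanishes in degrees $1$ and $2$.
The space $\fj/[\fu,\fj]$ is the part of $H_2(\fm)$ of degree at least $3$, that is, the space of non-quadratic defining relations of $\fm$.

Hain's central line is detected by the \emph{core of the Casson invariant}.
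This is a homomorphism $I(3)\to\Z$, found by Morita~\cite{Morita89}, that is invariant under conjugation by $\Mod$.
It vanishes on $\gamma_3I$, but by~\cite{Hain97} it vanishes on no $I(k)$.
So it cannot be read off from the action on any nilpotent quotient of $\pi$, and in this sense it is a secondary invariant.

Morita~\cite{Morita99} and Hain~\cite{HainSurvey} asked whether $\fj$ is zero, which would say that there are no further secondary invariants.
The evidence so far concerns degrees that are small compared with the genus.
In such a range, Kupers and Randal-Williams~\cite{KRW} showed that $\fj$ can contain only trivial representations.
Naef and Willwacher~\cite{NW}, using their work with Felder~\cite{FNW}, then showed that $\fj_d=0$ for $d\leq g/3$.
We show that trivial representations do occur in higher degrees.

\begin{maintheorem}\label{mt:relations}
Fix an even integer $n\geq 4$.
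For every sufficiently large $g$ such that $g+n/2$ is odd, the space $\fj/[\fu,\fj]$ contains a nonzero $\Sp(H)$--invariant vector of degree
\[2(n^2-1)g-4.\]
\end{maintheorem}

Each $g$ satisfies the parity condition for half of the even integers $n$.
So in large genus the question of Morita and Hain has a negative answer in arbitrarily many degrees.
For the mapping class group itself this means the following.

\begin{maintheorem}\label{mt:invariants}
Fix $N\geq 1$.
For every sufficiently large $g$ there are an integer $k$ and homomorphisms
\[f_1,\ldots,f_N\co I(k)\to\Z,\]
invariant under conjugation by $\Mod$, whose restrictions to $I(k')\cap\gamma_3I$ are linearly independent for every $k'\geq k$.
\end{maintheorem}

\begin{remark}
The restriction to $\gamma_3I$ shows that the $f_j$ are independent of the core of the Casson invariant.
The restriction to $I(k')$ shows that no nonzero combination of them is determined by finitely many Johnson or Morita homomorphisms, or by the crossed homomorphisms of Day~\cite{Day} that extend these.
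\end{remark}

\begin{maincorollary}\label{mc:degrees}
For every constant $C$ and every sufficiently large $g$, the graded Lie algebra $\fm$ has no homogeneous presentation whose relations have degree at most $Cg$.
\end{maincorollary}

We prove Main Theorem~\ref{mt:relations} by pairing a $2$--cycle with a functional.
The cycle lives in a complex of graphs, and it comes from Young diagrams with columns longer than $2g$.
Evaluating graphs on $\mathfrak{psq}(n)$ and taking a Berezin integral gives a cocycle on this complex, in the manner of Kontsevich~\cite{Kontsevich} and Barannikov~\cite{Barannikov}.
This cocycle vanishes on our cycle, because the supergroup $Q(n)$ has volume zero.
The main construction divides it by that volume.
The idea of such a division is familiar from modified traces~\cite{GKP}.
The difficulty here is that the modules involved are not all projective.

Section~\ref{se:preliminaries} collects the results that we quote.
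Section~\ref{se:mainconstruction} constructs the functional, and Section~\ref{se:cycles} constructs the cycle.
The results above are deduced in Section~\ref{se:proofs}.

\section{Preliminaries}\label{se:preliminaries}
Until Section~\ref{se:proofs} all vector spaces are complex, and we use the same names for the complexifications of the Lie algebras above.
We fix an even $n\geq 4$ and set
\[r=n^2-1,\qquad d=2gr-4.\]
Constants may depend on $n$ but not on $g$.

\subsection{Littlewood complexes}\label{ss:Littlewood}
Let $V_g=H\otimes\C$ and $V=\bigcup_gV_g$.
We use the category of algebraic representations of $\Sp(V)$, for which see Sam and Snowden~\cite[Section~4]{SS}.
In this category the Schur functor $S_\lambda V$ is injective.
Its socle $V_\lambda$ is the space of traceless tensors.
For a representation $M$, let $M_g$ be its invariants under the symplectic group of $V_g^\perp$.
Then $(S_\lambda V)_g=S_\lambda V_g$.

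For a superspace $E$, the space $\Sym(E\otimes V)\otimes\Lambda(\Lambda^2E)$ has a differential that contracts two factors of $V$ and records the two factors of $E$ in $\Lambda^2E$.
It decomposes as a complex:
\begin{equation}\label{eq:Koszul}
\Sym(E\otimes V)\otimes\Lambda(\Lambda^2E)=\bigoplus_\lambda S_\lambda E\otimes J_\lambda.
\end{equation}
The \emph{Littlewood complex} $J_\lambda$ is an injective resolution of $V_\lambda$.
In pictures, its term of degree $e$ is obtained from $S_\lambda V$ by joining $e$ pairs of tensor factors by odd edges.
The following is the main theorem of~\cite{SSW} for the symplectic group, dualized and written in terms of the column lengths $\lambda^t_j$.

\begin{theorem}[Sam--Snowden--Weyman]\label{th:SSW}
Set $x_j=\lambda^t_j-j-g$ for $j\geq1$.
The complex $(J_\lambda)_g$ is exact unless the numbers $|x_j|$ are nonzero and distinct.
In that case its cohomology is the irreducible representation of $\Sp(V_g)$ labeled by $\mu$, where $(\mu^t_j-j-g)_j$ is the decreasing rearrangement of $(-|x_j|)_j$.
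It lies in degree
\[\sum_{x_j>0}c_j,\qquad\text{where } c_j=\#\{l: |x_l|\leq x_j\}.\]
\end{theorem}

It follows from the statement that
\begin{equation}\label{eq:sizes}
|\lambda|-|\mu|=2\sum_{x_j>0}x_j,\qquad c_j=x_j-g+\mu^t_{c_j}\ \text{ when }x_j>0.
\end{equation}
For $m\geq0$, let $\Theta=\Theta(m)$ be the partition with $r$ columns of length $h=m+2g+r+1$ followed by $m$ columns of length $r$.
Then the cohomology of $(J_\Theta)_g$ is the trivial representation, in degree
\begin{equation}\label{eq:e}
e=rm+r(r+1)/2,\qquad\text{and}\qquad|\Theta|=2gr+2e.
\end{equation}

\subsection{The graph complex}\label{ss:graphs}
Let $L$ be spanned by connected graphs with legs labeled by $V$, in which every vertex has valence at least three, counting legs.
Loops are allowed and edges are odd.
The differential splits a vertex, or glues two legs into an edge using the symplectic form.
The bracket glues a leg of one graph to a leg of another.
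Then $L_g$ is the dg Lie algebra $\mathsf{GC}_{(g),1}$ with tadpoles from~\cite{FNW}.

The Chevalley--Eilenberg chain complex $X$ of $L$ is spanned by the graphs that need not be connected.
The \emph{weight} of a graph is the sum of $(\text{valence}-2)$ over its vertices.
Its homological degree in $X$ is its weight minus its number of edges.
So a trivalent tree has degree $1$ in $X$ and degree $0$ in $L$.
Weight corresponds to degree in $\fu$.

Let $\fn$ be the kernel of the map $\fu\to H$ given by contraction on $\fu_1$.

\begin{theorem}[{\cite[Theorems~1 and~3]{FNW}, \cite[Sections~2.2 and~3.1]{NW}}]\label{th:FNW}
The complex $L_g$ has no cohomology in negative degrees, and $H^0(L_g)$ injects in $\mathfrak h$.
The Johnson homomorphism on $\fn$ factors through a map $\fn\to H^0(L_g)$.
In weights at most $g/3$ this map is an isomorphism, and $H^0(L_g)$ agrees there with a quadratically presented Lie algebra.
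\end{theorem}

So $\bar\fn=\fn/\fj$ is a subalgebra of $H^0(L_g)$.
The truncation $\tau_{\leq0}L_g\subset L_g$ is quasi-isomorphic to $H^0(L_g)$, and we obtain a map
\begin{equation}\label{eq:comparison}
H_2(\bar\fn)\to H_2(X_g).
\end{equation}

\begin{lemma}\label{le:reduction}
For $g\geq9$ and $w\geq3$, we have $H_2(\bar\fn)_w\cong(\fj/[\fu,\fj])_w$.
\end{lemma}

\begin{proof}
Since $\fu$ is quadratic, the Hochschild--Serre spectral sequence of $\fn\to\fu\to H$ shows that $H_1(\fn)$ is generated over $\Sym H$ in weights at most $2$.
It vanishes in weight $2$ by Theorem~\ref{th:FNW}, so it lies in weight $1$.
The spectral sequence now shows that $H_2(\fn)$ is generated in weights at most $3$.
It vanishes in weight $3$, so it lies in weight $2$.
The five-term sequence then gives $H_2(\bar\fn)_w\cong(\fj/[\fn,\fj])_w$.

A complement to $\fn$ in $\fu$ lies in the ideal $\mathfrak p$ of $\fu$ that comes from pushing the boundary.
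Modulo a center in degree $2$, this ideal is the graded Lie algebra of the closed surface group, which acts faithfully on itself by inner derivations (see~\cite{Hain97}).
So $[\mathfrak p,\fj]\subset\mathfrak p\cap\fj=0$, and $[\fn,\fj]=[\fu,\fj]$.
\end{proof}

\subsection{Queer supergroups}\label{ss:supergroups}
The Lie superalgebra $\mathfrak q(n)$ of the supergroup $Q(n)$ has a copy of $\mathfrak{gl}_n$ in each parity.
The bracket is the anticommutator on two odd elements and the commutator otherwise.

Let $G$ be an algebraic supergroup whose even part $G_0$ is reductive.
Then projective and injective $G$--modules coincide.
We work in the homotopy category $\cD(G)$ of complexes of injective modules, as Benson and Krause~\cite{BK} do for finite groups.
A complex of modules defines an object by tensoring it with an injective resolution of the trivial module $\one$.
We allow morphisms of both parities.
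For bounded complexes $M$ and $M'$, the morphisms $M\to M'[*]$ are the cohomology of the \emph{Cartan complex}
\[\big(\C[\mathfrak g_{\bar1}]\otimes\Hom(M,M')\big)^{G_0}.\]
Its differential is that of $\Hom(M,M')$ plus the action of the variable $x\in\mathfrak g_{\bar 1}$.

Let $\bp\to\one$ be a projective resolution and let $\bt$ be its cone.
Tensoring with $\bt$ is the localization that kills projective modules.
A morphism $M\to M'$ lifts to $\bp\otimes M'$ if and only if this localization kills it.
If $M$ is projective, the lift exists and is unique.

If $G=G'\times G''$, we call a $G$--module \emph{$G'$--projective} if it is a summand of $P\otimes M$, for a projective $G'$--module $P$ and some $G$--module $M$.
The object $\bt$ of $G'$ kills bounded complexes of such modules.
The property passes to duals and tensor products, to $G''$--invariants, and to modules induced in either factor.
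A module that has the property for two factors of $G$ has it for their product.

Now let $G$ be a product of queer supergroups.
The invariant integral on $\C[G]$ defines the \emph{norm} $Nv=\int g\cdot v$.
On a projective module $P$ it is an isomorphism from coinvariants to invariants.
So it identifies $\Hom(\one,\bp)$ with $\C$.
For $T\in P^G$ and $\phi\in(P^*)^G$, the composition of $T\co\one\to P$ with the lift $P\to\bp$ of $\phi$ is the number
\[\langle T,\phi\rangle_G=\phi(N^{-1}T).\]
This pairing is perfect, and it is symmetric in $P$ and $P^*$ up to sign.

Let $K=K_1\times\cdots\times K_{n/2}$ be the block diagonal subgroup $Q(2)^{n/2}$ of $Q(n)$.

\begin{lemma}\label{le:splitting}
For projective $Q(n)$--modules and $Q(n)$--invariant $T$ and $\phi$, the number $\langle T,\phi\rangle_K$ is a fixed nonzero multiple of $\langle T,\phi\rangle_{Q(n)}$.
\end{lemma}

\begin{proof}
Write $T=\int_{Q(n)}g\cdot T'$, and choose a function $f$ on $Q(n)$ whose integral over each coset $Kg$ is $1$.
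Then $T$ is the $K$--norm of $\int f(g)\,g\cdot T'$, on which $\phi$ takes the value $\phi(T')\int f$.
The factor $\int f$ is the volume of $Q(n)/K$.
Serganova and Sherman~\cite{SSh} proved that $K$ is a splitting subgroup of $Q(n)$, which means that this volume is nonzero~\cite[Theorem~1.3]{SSV}.
\end{proof}

Let $F=Q(1)^2\subset Q(2)$, let $R=\Ind_F^{Q(2)}\one$, and let $\eta\co\one\to R$ be the unit.
Let $\epsilon\co\one\to\one[1]$ be the morphism given by the polynomial $\tr x$.

\begin{lemma}\label{le:transfer}
There is a morphism $s\co R\to\one[1]$ in $\cD(Q(2))$ with $s\eta=\epsilon$.
\end{lemma}

\begin{proof}
The ring $R=\C[Q(2)/F]$ has an invariant integral, given by a nowhere vanishing Berezin form~\cite[Section~5]{SSV}.
Its cohomology ring is that of $F$, which is $\C[x_1,x_2]$.
For $f$ in this ring, let $s_f$ be multiplication by $f$ followed by the integral.
A general $x=\diag(x_1,x_2)$ has exactly two zeros on $Q(2)/F$, and they are nondegenerate.
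The localization formula of~\cite{SV} expresses the integral of an $x$--invariant function as a sum of its values at the zeros with nonzero coefficients.
So
\[(s_f\eta)(x)=\alpha_1f(x_1,x_2)+\alpha_2f(x_2,x_1),\]
where $\alpha_1,\alpha_2\neq0$ depend only on $x$.
This cannot vanish for both $f=1$ and $f=x_1$.
But $s_1\eta$ is a constant and $s_{x_1}\eta$ is a multiple of $\epsilon$.
So a multiple of $\epsilon s_1$ or of $s_{x_1}$ is the required morphism.
\end{proof}

\section{The main construction}\label{se:mainconstruction}
\subsection{Preliminary definitions}\label{ss:definitions}
Let $\fl=\mathfrak{psq}(n)$.
This simple Lie superalgebra has even part $\mathfrak{gl}_n/\C$ and odd part $\mathfrak{sl}_n$, so its dimension is $(r|r)$.
The trace pairing between the two parts is an odd invariant form.
The group $Q(n)$ acts on $\fl$ and preserves the form.

The inverse of this form and the symplectic form of $V$ give an odd Laplacian $\Delta$ on $\Sym(\fl^*\otimes V)$, with $\Delta^2=0$.
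Let $O$ be the subcomplex of polynomials of even degree at most $3d$.
We place polynomial degree $d+2p$ in homological degree $p$.
After a Fourier transform in the odd variables, $\Delta$ is a de Rham differential.
So $H_2(O_g)$ is one-dimensional, spanned by the product of the $2gr$ odd variables.

An odd element $x\in\mathfrak q(n)$ acts on $O_g$ by the bracket with a quadratic function $\mu_x$.
Let $Z_x(f)$ be the Berezin integral of $e^{\mu_x}f$ over the odd subspace $\fl_{\bar1}\otimes V_g^*$.
We have $\Delta\mu_x=0$, and the bracket $\{\mu_x,\mu_x\}$ vanishes on this subspace.
The Berezin integral kills the image of $\Delta$, so $Z_x((\Delta+x)f)=0$.
Thus $Z$ is a Cartan cocycle, and it defines a morphism
\[Z\co O_g\to\one[2].\]

Let $\fT$ be the space of polynomial functions of order at least $3$ on the parity shift $\Pi\fl$, with its odd Poisson bracket.
The structure constants of $\fl$ form a cubic $S\in\fT$ with $\{S,S\}=0$.
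Let $C(\fT)$ be the part of weight $d$ of the Chevalley--Eilenberg cochain complex of $\fT$.
Here a coordinate on the functions of degree $k$ has weight $k-2$ and homological degree $k-3$.
Place an element of $\fT$ at each vertex of a graph and contract along the edges.
This is the usual weight system~\cite{Kontsevich,Barannikov}, and it gives a chain map
\[W\co X\to\big(C(\fT)\otimes O\big)^{Q(n)}\]
in weight $d$.
Splitting vertices corresponds to the differential of $C(\fT)$, and gluing legs corresponds to $\Delta$.
From now on $X$ means its part of weight $d$.

For $A\subset\{1,\ldots,n\}$, write $\fl=\fl_A\oplus\fb_A$, where $\fb_A$ is spanned by the matrix entries with exactly one index in $A$.
The circle that scales the basis vectors indexed by $A$ acts trivially on $\fl_A$ and with weights $\pm1$ on $\fb_A$.
Let $\rho_A$ be the operation on $\fT$ that sets the coordinates of $\fb_A$ to zero.
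A function invariant under the circle has no terms linear in $\fb_A$.
So on invariant functions, $\rho_A$ is an idempotent endomorphism of Lie superalgebras.

Let $A_j=\{2j-1,2j\}$ be the block of $K_j$, and let $F_j=Q(1)^2$ be the diagonal subgroup of $K_j$.
Let $K_j'\subset K_j$ and $F_j'\subset F_j$ be the subgroups with the same even parts and with traceless odd parts.

\begin{definition}
For $\nu\in\{0,1,2\}^{n/2}$, let $\fT_\nu\subset\fT$ consist of the functions that are invariant, for each $j$,
\begin{itemize}
\item under the center of $(K_j)_0$ if $\nu_j=0$,
\item under the diagonal torus of $(K_j)_0$ if $\nu_j=1$, and
\item under $K_j$ if $\nu_j=2$.
\end{itemize}
Set $N_\nu=\prod_j(1-\rho_{A_j})\,C(\fT_\nu)$.
When $\nu_j=1$, let $\varpi_j$ be the idempotent $1-(1-\rho_{\{2j-1\}})(1-\rho_{\{2j\}})$ of $N_\nu$.
\end{definition}

The group $K_j$ acts on $N_\nu$ if $\nu_j=0$, the group $F_j$ acts if $\nu_j=1$, and $K_j$ acts trivially if $\nu_j=2$.
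Restriction of cochains gives equivariant maps $N_\nu\to N_{\nu'}$ for $\nu\leq\nu'$.
Since $S$ lies in every $\fT_\nu$, evaluation at $S$ gives compatible chain maps $\ev\co N_\nu\to\one$.

\begin{lemma}\label{le:projective}
If $\nu_j=0$, then the terms of $N_\nu$ are $K'_j$--projective.
If $\nu_j=1$, then they are $F_j'$--projective, and the terms of $(1-\varpi_j)N_\nu$ are $F_j$--projective.
\end{lemma}

\begin{proof}
Traceless $2\times2$ matrices satisfy $xy+yx=\tr(xy)$.
So where the center acts by $\pm1$, the odd part of $K'_j$ acts through a nondegenerate Clifford algebra.
Hence the standard module $U=\C^{2|2}$ and its dual are projective over $K_j'$ and over $F_j'$.
The module $\fb_{A_j}$ is a summand of $(U\oplus U^*)\otimes M$ for some $M$.
The factor $1-\rho_{A_j}$ keeps only cochains of positive degree in $\fb_{A_j}$.
This gives the first two statements.

In the same way, $\C^{1|1}$ is projective over $Q(1)$.
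The factor $1-\varpi_j$ keeps only cochains of positive degree in both $\fb_{\{2j-1\}}$ and $\fb_{\{2j\}}$.
So its image is projective for each of the two factors of $F_j$.
\end{proof}

\subsection{The renormalized functional}\label{ss:functional}
If $N_0$ were a complex of projective $K$--modules, we could lift $\ev$ to $\bp$.
It is not, and we correct for this one factor at a time.

\begin{definition}
Let $0\leq j\leq n/2$.
For $J\subset\{j+1,\ldots,n/2\}$, let $\nu(J)$ equal $2$ on $\{1,\ldots,j\}$, equal $1$ on $J$, and equal $0$ elsewhere.
Let $N^{(j)}\in\cD(K)$ be the total homotopy fiber of the strictly commutative cube
\[J\mapsto\Big(\prod_{l\in J}\Ind_{F'_l}^{K_l}\varpi_l\Big)N_{\nu(J)}.\]
The maps of the cube come from restriction of cochains and the units of induction.
\end{definition}

Call a $K$--equivariant chain map $\alpha\co P\to N_0$ \emph{clean} if for each $l$ its composition with $N_0\to\varpi_lN_{\nu(\{l\})}$ is zero.
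A clean map has an obvious lift to each $N^{(j)}$, with zero components at the vertices $J\neq\emptyset$.

\begin{proposition}\label{pr:lift}
There is a morphism $f\co N^{(0)}\to\bp$ in $\cD(K)$ such that for every clean map $\alpha$, the composition $P\to N^{(0)}\to\bp\to\one$ equals $\ev\circ\alpha$.
\end{proposition}

\begin{proof}
Let $\bp_j$ and $\bt_j$ be the objects of Section~\ref{ss:supergroups} for $K_j$, so that $\bp=\bigotimes_j\bp_j$.
It is enough to construct, for each $j$, a morphism $f_j\co N^{(j-1)}\to N^{(j)}$ that is killed by $\bt_j$ and is compatible with the lifts of clean maps.
Indeed, $f_j$ then lifts to $\bp_j\otimes N^{(j)}$.
We compose these lifts and apply $\ev\co N^{(n/2)}\to\one$.

Fix $j$.
Let $M$ and $M'$ be defined like $N^{(j)}$, but with $\nu_j=0$ and $\nu_j=1$ respectively.
We have maps $M\to M'\to N^{(j)}$ and
\[N^{(j-1)}=\fib\big(M\to\Ind_{F_j'}^{K_j}\varpi_jM'\big).\]
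Let $q\co N^{(j-1)}\to N^{(j)}$ be the natural map through $M$.
Let
\[\eta'\co N^{(j-1)}\to\Ind_{F_j}^{K_j}M'\qquad\text{and}\qquad q'\co\Ind_{F_j}^{K_j}M'\to R\otimes N^{(j)}\]
be the induced maps.
Then $q'\eta'=\eta q$, so Lemma~\ref{le:transfer} gives
\begin{equation}\label{eq:decomposition}
\epsilon q=sq'\varpi_j\eta'+sq'(1-\varpi_j)\eta'.
\end{equation}
By Lemma~\ref{le:projective}, the last term factors through a complex of $K_j$--projective modules.
So $\bt_j$ kills it.

The module $\Ind_{K_j'}^{K_j}\one$ is the two-dimensional extension classified by $\epsilon$, and it restricts to $\Ind_{F_j'}^{F_j}\one$.
So the fiber of
\[\Ind_{F_j}^{K_j}\varpi_jM'\to\Ind_{F'_j}^{K_j}\varpi_jM'\]
is a shift of its source, mapping to the source by $\epsilon$.
The natural map $u$ from $N^{(j-1)}$ to this fiber therefore satisfies $\varpi_j\eta'=\epsilon u$.
We define
\[f_j=q-sq'u.\]
The map $u$ vanishes on lifts of clean maps, so $f_j$ is compatible with them.

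Equation~(\ref{eq:decomposition}) shows that $\bt_j$ kills $\epsilon f_j$.
By Lemma~\ref{le:projective}, the terms of $N^{(j-1)}$ are $K_j'$--projective.
Their tensor products with $\Ind_{K_j'}^{K_j}\one$ are then $K_j$--projective.
So $\epsilon$ is invertible on $\bt_j\otimes N^{(j-1)}$, and $\bt_j$ kills $f_j$.
\end{proof}

We now map graphs to $N^{(0)}$.
For an index $c$, let $O^c\subset O$ be the subcomplex of functions that do not involve $\fb_{\{c\}}$.
Let $Y$ be the largest $K$--submodule of $N_0\otimes O$ with the following property: for each $j$ and each $c\in A_j$, its image in $\rho_{\{c\}}N_{\nu(\{j\})}\otimes O$ lies in $\rho_{\{c\}}N_{\nu(\{j\})}\otimes O^c$.
Then $Y$ is a subcomplex, and its terms are sums of Schur functors of $V$.
If the vertices of a graph do not involve $\fb_{\{c\}}$, then neither do its legs.
So $W$, followed by the projection to $N_0$, maps $X$ to $Y^K$.

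\begin{claim}\label{cl:Gaussian}
The morphism $Z\co Y_g\to N_0[2]$ has a canonical lift to $N^{(0)}[2]$.
\end{claim}

\begin{proof}
By Frobenius reciprocity, we may compute morphisms into each vertex of the cube with the Cartan complex of the corresponding subgroup.
So it suffices to show that the Cartan cocycle $\varpi_jZ_x$ is identically zero on $Y_g$ when $x$ is block diagonal and its $j$th block is diagonal and traceless.

Write $A_j=\{c,c'\}$.
On the odd subspace, $\mu_x$ is a constant times $\sum_l\tr\big(x(\theta_l\theta'_l-\theta'_l\theta_l)\big)$, where $\theta_l$ and $\theta_l'$ are the matrices of odd variables that belong to the $l$th handle.
Their $(c,c')$ entries occur in $\mu_x$ only with the coefficient $x_{cc}+x_{c'c'}$, which is zero.
These entries do not occur in $O^c$ or $O^{c'}$ either.
So $Z_x$ vanishes on $O^c_g$ and $O_g^{c'}$.
The claim follows, because $\varpi_j=\rho_{\{c\}}+\rho_{\{c'\}}-\rho_{\{c\}}\rho_{\{c'\}}$.
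\end{proof}

\begin{definition}[The renormalized functional]
Composing the lift of Claim~\ref{cl:Gaussian} with $f$ gives a morphism $Y_g\to\bp[2]$.
We let $\ell$ be the induced map
\[\ell\co H_2(X_g)\to H_2(Y_g^K)\to\Hom(\one,\bp)=\C.\]
\end{definition}

\subsection{The functional on products of trees}\label{ss:evaluation}
A \emph{tree of shape $\kappa$} is a linear combination of trivalent trees with $|\kappa|$ ordered legs, symmetrized by a Young symmetrizer of $\kappa$.
It defines a map $S_\kappa V\to L^0$.
Placing $S$ at the vertices turns it into a $Q(n)$--invariant tensor in $S_\kappa\fl^*$.

Fix $m$, and let $\Theta$ and $e$ be as in~(\ref{eq:e}).
A \emph{datum} consists of $a=e+2$ trees of shapes $\kappa_1,\ldots,\kappa_a$, together with an embedding of Schur functors
\[S_\Theta\subset S_{\kappa_1}\otimes\cdots\otimes S_{\kappa_a}.\]
The product of the trees has weight $|\Theta|-2a=d$ and degree $a$.
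Gluing its legs gives a chain map $J_\Theta[a]\to X$.
So the cohomology of $(J_\Theta)_g$ gives an invariant class
\[z\in H_2(X_g).\]

Let $P=S_\Theta\fl^*$.
Since $\Theta$ contains an $r\times r$ square, $P$ is a typical, hence projective, module over $\GL(\fl)$.
It is therefore projective over $Q(n)$ and over $K$.
A datum also determines a vector $T\in P^{Q(n)}$, the component of the product of the tree tensors.

In~(\ref{eq:Koszul}), take $E=\fl^*$ and evaluate $\Lambda^2E$ on the inverse form $\beta$.
This gives a chain map $P\otimes J_\Theta[a]\to O$.
On homology it gives an invariant functional
\[\phi\co P\to H_2(O_g)=\C,\]
which does not depend on the datum.

\begin{proposition}\label{pr:value}
We have $\ell(z)=\pm\langle T,\phi\rangle_K$.
\end{proposition}

\begin{proof}
The vector $T$ is a polynomial function of the cubic placed at the vertices.
This function is a $K$--map $\alpha\co P^*\to C(\fT_0)$ with values in the cocycles.
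It vanishes on any cubic that involves only $\fl_A$, for a nonempty proper subset $A$, because $S_\Theta\fl_A^*=0$.
Since $n\geq4$, the blocks $A_j$ are proper subsets.
So $\alpha$ maps to $N_0$ and is clean, and $\alpha\otimes1$ maps $P^*\otimes O$ to $Y$.

We now have two chain maps $J_\Theta[a]\to Y^K$, one through $X$ and one through $(P^*\otimes O)^K$.
They agree on $V_\Theta$.
The terms of $Y^K$ are injective representations of $\Sp(V)$, so the two maps are homotopic.
Using the second, we see that $\ell(z)$ is the composition
\[\one\xrightarrow{\ \phi\ }P^*\to N^{(0)}\xrightarrow{\ f\ }\bp.\]
By Proposition~\ref{pr:lift}, the morphism $P^*\to\bp$ here is the unique lift of $\ev\circ\alpha=T$.
\end{proof}

\begin{lemma}\label{le:phi}
The functional $\phi$ is nonzero.
\end{lemma}

\begin{proof}
The generators of $\Lambda(\Lambda^2E)$ are an $r\times r$ matrix $E_{\bar0}\otimes E_{\bar1}$ of even variables, together with the odd variables $\Sym^2E_{\bar1}$ and $\Lambda^2E_{\bar0}$.
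In the genus $g$ part of~(\ref{eq:Koszul}), consider
\[v=\det(E_{\bar0}\otimes E_{\bar1})^m\cdot\Lambda^{\rm top}(\Sym^2E_{\bar1})\cdot\Lambda^{\rm top}(E_{\bar1}\otimes V_g).\]
The middle factor makes $v$ a cocycle, and it is also why the operators $E_{\bar0}\to E_{\bar1}$ kill $v$.
The weight of $v$ is $\det^h$ on $E_{\bar1}$ and $\det^m$ on $E_{\bar0}$.
So $v$ is a highest weight vector in $P\otimes(J_\Theta)_g$.

Evaluate the even variables on $\beta$, send $\Lambda^2E_{\bar0}$ to zero, and keep $\Sym^2E_{\bar1}$ as Grassmann parameters.
The resulting bivector $\beta'$ is a translate of $\beta$ by a point of $\GL(\fl)$ over these parameters.
If $\phi$ were zero, then by equivariance the image of $v$ would be a boundary for the Laplacian of $\beta'$.
Every term of that Laplacian differentiates in an odd variable, so the Berezin integral kills its boundaries.
It does not kill the image of $v$.
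\end{proof}

Let $\sigma$ be the automorphism of $\mathfrak q(n)$ that sends an even matrix $y$ to $-y^t$ and an odd matrix $\theta$ to $i\theta^t$.
It multiplies the form on $\fl$, and hence every tree tensor, by $\zeta=-i$.

\begin{lemma}\label{le:sign}
If $g+n/2$ is odd, there is a vector $T\in P^{Q(n)}$ with $T\circ\sigma=\zeta^aT$ and $\langle T,\phi\rangle_{Q(n)}\neq0$.
\end{lemma}

\begin{proof}
The functional $\langle-,\phi\rangle_{Q(n)}$ is nonzero by Lemma~\ref{le:phi}.
We compute how it changes when its argument is composed with $\sigma$.
Each of the $e$ contractions in the definition of $\phi$ contributes $\zeta$.
The product of the odd variables contributes $\det(\sigma|\fl_{\bar1})^{2g}=(-1)^g$, since $r$ is odd.
The norm contributes the inverse of
\[\det(\sigma|\mathfrak q(n)_{\bar1})=i^{n^2}(-1)^{n(n-1)/2}=(-1)^{n/2}.\]
The total is $-\zeta^e=\zeta^a$.
So the functional is supported on the $\zeta^a$--eigenspace.
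\end{proof}

\section{Constructing the cycles}\label{se:cycles}
We need a datum with $\langle T,\phi\rangle\neq0$ whose class $z$ lies in the image of~(\ref{eq:comparison}).
The second condition will follow from the shapes of the trees alone.
Call a shape, or a tree of that shape, \emph{wide} if its first row has length at least $r+2$.

\begin{proposition}\label{pr:datum}
There are integers $m$ and $B\geq2r^2+4$ such that for all large $g$ with $g+n/2$ odd, there is a datum with $\langle T,\phi\rangle_{Q(n)}\neq0$ of the following kind.
\begin{itemize}
\item Exactly $B$ of its shapes are \emph{long}: they have $r$ columns, each of length $2g/B+O(1)$.
\item Its other shapes are wide and have bounded size.
\end{itemize}
\end{proposition}

\begin{proposition}\label{pr:lifting}
For large $g$, the class $z$ of a datum of this kind lies in the image of $H_2(\bar\fn)$.
\end{proposition}

\subsection{Choosing the trees}\label{ss:trees}
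The automorphism supergroup of $\fl$ is generated by the image of $Q(n)$ and by $\sigma$ (see Kac~\cite{Kac} and Serganova~\cite{Serganova}).
Let $\Xi$ be the supervariety of frames $\C^{r|r}\cong\fl$.
For $k\in\Z$, let $\cR_k$ be the space of $Q(n)$--invariant functions on $\Xi$ on which $\sigma$ acts by $\zeta^k$.
Then $\cR=\bigoplus_k\cR_k$ is the coordinate ring of the homogeneous space
\[\Omega=(\Xi\times\C^\times)/\Aut\fl.\]
The entries of a tree tensor, taken in a frame, are elements of $\cR_1$.

We use the Borel subgroup of $\GL(r|r)$ that puts the odd vectors first.
Let $\cH(m,h,k)\subset\cR_k$ be the space of highest weight vectors of weight $\det^m$ on the even part and $\det^h$ on the odd part.
These are invariant sections of a line bundle on the Grassmannian of $(0|r)$--dimensional subspaces of $\fl$.
That Grassmannian is a purely odd affine space.
So $\cH(m,h,k)$ is finite-dimensional, and an element that is nonzero modulo nilpotents is a unit.

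We will use a theorem of Kempf~\cite{Kempf}: if a vector is fixed by a subgroup that lies in no proper parabolic subgroup, then its orbit is closed.
The group $\GL_n$ acts irreducibly on $\fl_{\bar0}$ and on $\fl_{\bar1}$.
So the theorem applies to $\GL_n$--invariant tensors and the group $\SL_r\times\SL_r$.

\begin{lemma}\label{le:wide}
Let $\cS\subset\cR$ be the subalgebra generated by the entries of wide trees.
There is a unit $D\in\cH(m_1,h_1,a_1)\cap\cS$, with $rm_1>a_1$, such that $\cR=\cS[D^{-1}]$.
\end{lemma}

\begin{proof}
The tree $\langle y,\ad(y_0)^{r+3}y'\rangle$ is nonzero for a semisimple even element $y_0$.
So some tree $T_0$ whose shape has first row of length at least $r+3$ gives a nonzero tensor.
Let $T_1$ be obtained from $T_0$ by inserting a bracket in the first leg.
The shapes of its components contain the shape of $T_0$ with a box removed, so they are wide.

Since $\fl$ is simple, $T_0$ is nondegenerate in its first leg.
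So a linear map that multiplies $T_0$ and $T_1$ by the same scalar preserves the bracket.
This holds over any supercommutative base.
Hence the entries of $T_0$ and $T_1$ embed $\Omega$ as a locally closed orbit in an affine superspace.

By Kempf's theorem, the orbits of $\SL_r\times\SL_r$ in $\Omega$ are closed in this superspace.
The quotient of the reduced closure of $\Omega$ by this group is an affine toric variety, and $\Omega$ is the preimage of its open orbit.
So there is a nonconstant homogeneous semi-invariant $D_0\in\cS$ of $\GL_r\times\GL_r$ with $\cR=\cS[D_0^{-1}]$.

The odd part of $\mathfrak q(n)$ acts freely on the Grassmannian, since none of its nonzero elements kills $\fl_{\bar1}$.
So there is an invariant section $D_1$ with the same weights as $D_0$ and the same reduction.
Then $D_1=D_0(1+y)$ with $y\in\cR$ nilpotent.
By the binomial theorem, each element of $\cR$ is carried into $\cS$ by all high powers of $D_1$.
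Let $D$ be a high power of $D_1$.
An entry of a wide tree has degree at least $2$ in the even frame vectors, so $rm_1\geq2a_1>0$.
\end{proof}

\begin{lemma}\label{le:long}
There are integers $q,b\geq1$ and $h_0$, and trees $U_0,U_1,\ldots$ with the following properties.
The shape of $U_0$ has at most $r$ columns, and the shape of $U_j$ is obtained from it by adding $qj$ rows of length $r$.
For any $j_1,\ldots,j_b$, some multilinear expression in the entries of $U_{j_1},\ldots,U_{j_b}$ is a unit in $\cH(0,h_0+q\sum j_l,b)$.
\end{lemma}

\begin{proof}
We use the method of Razmyslov~\cite{Razmyslov} and Zubrilin for absorbing traces.
Let $\xi=(\xi_1,\ldots,\xi_r)$ be a basis of $\fl_{\bar1}$.
It generates $\fl$.
The only proper nonzero $\mathfrak{sl}_n$--submodules of the ungraded space $\fl$ are the diagonal copies of $\mathfrak{sl}_n$ and the two summands, and $\ad\fl_{\bar1}$ preserves none of them.
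So by Burnside's theorem, every endomorphism of $\fl$ is a polynomial in the $\ad\xi_l$.

For such polynomials $w_0,\ldots,w_r$, consider the combination of trees
\[p(y;\xi)=\sum_{\tau\in S_r}\operatorname{sgn}(\tau)\,\big\langle\xi_1,\ w_0\ad(y_{\tau(1)})w_1\cdots\ad(y_{\tau(r)})w_r\,\xi_1\big\rangle,\]
where $y_1,\ldots,y_r\in\fl_{\bar1}$.
We can choose the $w_l$ to have rank one at a given $\xi$, in such a way that $p$ is a determinant of $r$ independent matrix coefficients.
So we may assume $p\neq0$.

If $w$ is a word of even length in the $\ad\xi_l$, then
\[\sum_lp(y_1,\ldots,wy_l,\ldots,y_r;\xi)=\tr(w|\fl_{\bar1})\,p(y;\xi).\]
So $p(\xi;\xi)$, times any polynomial in these traces, is the value of a combination of trees.
The algebra of traces is stable under $\GL_r$ and contains nonzero elements of positive degree.
By Kempf's theorem it contains a nonzero $\SL_r$--invariant of positive degree, which is a multiple of $\det(\xi)^q$ for some $q$.

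Let $p_0$ be a highest weight vector in the $\GL_r$--module generated by $p(\xi;\xi)$.
Then $\det(\xi)^{qj}p_0$ is the reduced highest weight entry of a tree $U_j$ of the stated shape.
By Kempf's theorem again, some $\SL_r$--invariant polynomial of degree $b\geq1$ in the odd-frame entries of $U_0$ has nonzero reduction.
Its polarization is the required expression.
It involves only the odd frame vectors, so it is a highest weight vector.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:datum}]
Let $a_0=r(r+1)/2+2$.
Choose a multiple $l$ of $b$ so large that
\[D^l\,\cH(0,h',a_0)\subset\cS\quad\text{for }0\leq h'<q,\]
and so that $B=l(rm_1-a_1)$ is at least $2r^2+4$.
Set $m=lm_1$.
Then
\[a_0+la_1+B=e+2=a.\]

For large $g$ we can choose $h'$ in this range, and indices $j_1,\ldots,j_B$ that differ by at most one, so that
\[h'+lh_1+Bh_0/b+q\textstyle\sum j_k=m+2g+r+1=h.\]
The shapes of the $U_{j_k}$ are then long.
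Let $U$ be the product of $B/b$ units from Lemma~\ref{le:long} made from these trees.
Since $D$ and $U$ are units,
\[\cH(m,h,a)=U\cdot D^l\,\cH(0,h',a_0).\]

The highest weight entry of the vector $T$ of Lemma~\ref{le:sign} lies in $\cH(m,h,a)$.
So it is $U$ times an element of one of finitely many fixed finite-dimensional subspaces of $\cS$.
Polynomial representations of $\GL(r|r)$ are semisimple, so this element lifts to a highest weight vector in a fixed finite sum of tensor products of wide shapes.
Its product with $U$ is a highest weight vector of weight $\Theta$.
So $T$ is a sum of vectors of data of the required kind, and one of them pairs nontrivially with $\phi$.
\end{proof}

\subsection{Lifting to the Johnson image}\label{ss:lifting}
\begin{proof}[Proof of Proposition~\ref{pr:lifting}]
Let $L'$ be the dg Lie algebra of connected graphs with legs in $V_g$ and vertices colored by $1,\ldots,a$.
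A vertex of color $j$ has degree $0$, and its half-edges are symmetrized by $\kappa_j$.
The differential only glues legs.
Substituting the trees of the datum for the vertices gives a map $L'\to L_g$.

The algebra $L'$ is graded by the number of vertices of each color.
In the multidegree given by a subset $A\subset\{1,\ldots,a\}$, its Chevalley--Eilenberg complex is the sum of the complexes $(J_\lambda)_g[|A|]$ over the constituents $S_\lambda$ of $\bigotimes_{j\in A}S_{\kappa_j}$.
Take an equivariant multigraded minimal free model of $L'$.
Its generators are the Chevalley--Eilenberg homology, shifted down by one degree.
The class $z$ comes from an invariant generator $z'$ of multidegree $\{1,\ldots,a\}$.

Let $c(\mu)$ be the number of boxes in the first $r$ columns of $\mu$.
Call an irreducible space of generators, of type $\mu$ and multidegree $A$, \emph{relevant} if $A$ is a proper subset and
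\begin{equation}\label{eq:relevant}
|\mu|\leq\sum_{j\notin A}|\kappa_j|,\qquad c(\mu)\leq\sum_{j\notin A}c(\kappa_j).
\end{equation}
Both $|\mu|$ and $c(\mu)$ are subadditive under tensor products of symplectic representations, and these representations are self-dual.
On a generator of multidegree $A$, both are at most their sums over the $\kappa_j$ with $j\in A$.
So the differential of $z'$, or of a relevant generator, involves only relevant generators.
Hence $z'$ and the relevant generators generate a minimal dg Lie subalgebra $\mathfrak f$.

We claim that a relevant generator with $|A|\geq2$ has Chevalley--Eilenberg degree at least $2$.
Granting this, $\mathfrak f$ lies in nonnegative homological degrees, and $H_0(\mathfrak f)$ is generated by the traceless single vertices.
Since $L'$ lies in nonnegative cohomological degrees, the map $\mathfrak f\to L'$ factors through $H_0(\mathfrak f)$.
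So $z$ comes from the second homology of the subalgebra of $H^0(L_g)$ generated by the traceless trees of the datum.

This subalgebra lies in $\bar\fn$.
Indeed, each shape has at most $g-2$ rows, so the labels of a highest weight vector lie in an isotropic subspace of $V_{g-2}$.
A tree with such labels is cohomologous to a sum of combs.
A comb is an iterated bracket of traceless tripods, whose extra legs alternate between the last two handles.

It remains to prove the claim.
Consider a relevant generator that comes from $\lambda$, and use the notation of Theorem~\ref{th:SSW}.
Its degree is $|A|-e'$, where $e'=\sum_{x_j>0}c_j$.
We may assume that the number $t$ of positive $x_j$ is at least one.
Suppose $A$ contains $B'$ long shapes, and set $y=g(2B'/B-1)$.
Then
\[|\lambda|=r(g+y)+O(1),\qquad x_j\leq y+O(1).\]
From~(\ref{eq:sizes}) and~(\ref{eq:relevant}) we get
\[\sum_{x_j>0}x_j\geq|\lambda|-|\Theta|/2=ry-O(1).\]
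The first $t$ columns of $\lambda$ contain more than $tg+\sum_{x_j>0}x_j$ boxes.
So for large $g$ we have $t\leq r$ and $y\geq0$.
In particular $|A|\geq B/2\geq r^2+2$.
If $y>0$, then $y\geq g/B$.
In that case $t=r$, and only $O(1)$ boxes lie outside the first $r$ columns.
There are three cases.

If $y=0$, the positive $x_j$ are bounded.
A column counted by $c_j$ then has length at least $g-O(1)$, and there are at most $r$ such columns.
So $e'\leq r^2$ and the degree is at least $2$.

If $0<y<g$, then $x_j\leq g-2g/B+O(1)$, while $|x_l|\geq g-O(1)$ for $l>r$.
Again $c_j\leq r$, and the degree is at least $2$.

If $y=g$, then every shape outside $A$ is wide.
The $r$ numbers $c_j$ are distinct, so~(\ref{eq:sizes}) gives
\[e'\leq\tfrac12(|\lambda|-|\mu|)-gr+c(\mu)\leq\tfrac12(|\lambda|+c(\mu))-gr.\]
By~(\ref{eq:e}) and~(\ref{eq:relevant}), this is at most
\[e-\tfrac12\sum_{j\notin A}\big(|\kappa_j|-c(\kappa_j)\big)\leq e-(a-|A|)=|A|-2.\]
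This proves the claim.
\end{proof}

\section{Proofs of the main theorems}\label{se:proofs}
\begin{proof}[Proof of Main Theorem~\ref{mt:relations}]
Take the datum of Proposition~\ref{pr:datum}.
By Proposition~\ref{pr:value} and Lemma~\ref{le:splitting}, its class $z$ has $\ell(z)\neq0$.
So $z$ is a nonzero invariant vector of weight $d$ in $H_2(X_g)$.
By Proposition~\ref{pr:lifting} it comes from $H_2(\bar\fn)_d$, which therefore contains a nonzero invariant vector.
Lemma~\ref{le:reduction} identifies this space with $(\fj/[\fu,\fj])_d$.
The existence of an invariant vector descends from $\C$ to $\Q$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{mt:invariants}]
Apply Main Theorem~\ref{mt:relations} to $n=4,6,\ldots,4N+2$.
For all large $g$, we get $N$ nonzero invariant functionals $\psi_1,\ldots,\psi_N$ on $\fj/[\fu,\fj]$, supported in distinct degrees $d_1<\cdots<d_N$.
Set $k=d_N+2$.

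We use Hain's description of the relative Mal'cev completion of $\Mod$ (see~\cite{Hain97,HainSurvey}).
It identifies this completion with $\Sp(H)\ltimes\exp\hat\fu$, where $\hat\fu$ is the degree completion of $\fu$.
The image of $I$ is Zariski dense in $\exp\hat\fu$.
The identification can be chosen so that $\hat\fu$ acts on the Mal'cev Lie algebra of $\pi$ through the graded map $\fu\to\mathfrak h$.
So $I(k')$ is the preimage of $\exp(\fj+\hat\fu_{\geq k'-1})$.

For $\alpha\in I(k)$, let $f_l(\alpha)$ be the value of $\psi_l$ on the component of $\log\alpha$ of degree $d_l$.
Since $\psi_l$ is invariant and kills $[\fu,\fj]$, the Baker--Campbell--Hausdorff formula shows that $f_l$ is a conjugation-invariant homomorphism.
It factors through a subgroup of the finitely generated nilpotent group $I/\gamma_kI$.
So after rescaling, it takes integer values.

Let $k'\geq k$.
The image of $\gamma_3I$ in $\exp(\fu_{\geq3}/\fu_{\geq k'-1})$ is a lattice.
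It therefore meets the rational subgroup defined by $\fj$ in a lattice.
The elements of this intersection come from $I(k')\cap\gamma_3I$, and their logarithms span $\fj/\fj_{\geq k'-1}$.
So the $f_l$ are linearly independent on $I(k')\cap\gamma_3I$.
\end{proof}

\begin{proof}[Proof of Main Corollary~\ref{mc:degrees}]
Choose an even $n\geq 4$ with $2(n^2-1)>C$.
For all large $g$, Main Theorem~\ref{mt:relations} applies to $n$ or to $n+2$.
So $H_2(\fm)$ is nonzero in a degree greater than $Cg$.
Every homogeneous presentation of $\fm$ has a relation in that degree.
\end{proof}

\section{Final remarks}\label{se:finalremarks}
Our argument does not say how large $g$ must be for a given $n$.
The functional $\ell$ is defined in every genus.
The missing information is in Lemma~\ref{le:wide} and Lemma~\ref{le:long}, where we have not bounded the degrees of the semi-invariants.

We do not know whether $\fm$ is finitely presented, or whether $\fj$ is finite-dimensional, for any fixed large $g$.
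The cycles of this paper cannot decide this.
Each tree in a datum has at least three legs, so $3(e+2)\leq2gr+2e$, and this forces $r<4g$.
So only finitely many $n$ contribute in each genus.

Finally, the core of the Casson invariant has descriptions in terms of homology spheres and of signatures of surface bundles.
The homomorphisms of Main Theorem~\ref{mt:invariants} seem to be of a different nature.
By the theorem of Naef and Willwacher, the elements of $\fj$ that they detect die when enough handles are added to $\Sigma$.
It would be interesting to have a topological construction of these homomorphisms that explains their dependence on the genus.

\begin{thebibliography}{99}
\bibitem{Barannikov} S. Barannikov, \emph{Modular operads and Batalin--Vilkovisky geometry}, Int. Math. Res. Not. (2007); and \emph{Noncommutative Batalin--Vilkovisky geometry and matrix integrals}, C. R. Math. Acad. Sci. Paris 348 (2010).
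\bibitem{BK} D. Benson and H. Krause, \emph{Complexes of injective $kG$-modules}, Algebra Number Theory 2 (2008).
\bibitem{Day} M. B. Day, \emph{Extending Johnson's and Morita's homomorphisms to the mapping class group}, Algebr. Geom. Topol. 7 (2007), 1297--1326.
\bibitem{FNW} M. Felder, F. Naef and T. Willwacher, \emph{Stable cohomology of graph complexes}, Selecta Math. 29 (2023); arXiv:2106.12826.
\bibitem{GKP} N. Geer, J. Kujawa and B. Patureau-Mirand, \emph{Generalized trace and modified dimension functions on ribbon categories}, Selecta Math. 17 (2011).
\bibitem{Hain97} R. Hain, \emph{Infinitesimal presentations of the Torelli groups}, J. Amer. Math. Soc. 10 (1997), 597--651.
\bibitem{HainSurvey} R. Hain, \emph{Johnson homomorphisms}, EMS Surv. Math. Sci. 7 (2020); arXiv:1909.03914.
\bibitem{Johnson} D. Johnson, \emph{A survey of the Torelli group}, Contemp. Math. 20 (1983), 165--179.
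\bibitem{Kac} V. G. Kac, \emph{Lie superalgebras}, Adv. Math. 26 (1977), 8--96.
\bibitem{Kempf} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978), 299--316.
\bibitem{Kontsevich} M. Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics, Vol.~II, Birkh\"auser, 1994.
\bibitem{KRW} A. Kupers and O. Randal-Williams, \emph{On the Torelli Lie algebra}, Forum Math. Pi 11 (2023).
\bibitem{Morita89} S. Morita, \emph{Casson's invariant for homology $3$-spheres and characteristic classes of surface bundles I}, Topology 28 (1989), 305--323.
\bibitem{Morita93} S. Morita, \emph{Abelian quotients of subgroups of the mapping class group of surfaces}, Duke Math. J. 70 (1993), 699--726.
\bibitem{Morita99} S. Morita, \emph{Structure of the mapping class groups of surfaces: a survey and a prospect}, Geom. Topol. Monogr. 2 (1999), 349--406.
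\bibitem{NW} F. Naef and T. Willwacher, \emph{The Johnson homomorphism, embedding calculus and graph complexes}, arXiv:2602.09915.
\bibitem{Razmyslov} Yu. P. Razmyslov, \emph{Identities of algebras and their representations}, Transl. Math. Monogr. 138, Amer. Math. Soc., 1994.
\bibitem{SS} S. V Sam and A. Snowden, \emph{Stability patterns in representation theory}, Forum Math. Sigma 3 (2015); arXiv:1302.5859.
\bibitem{SSW} S. V Sam, A. Snowden and J. Weyman, \emph{Homology of Littlewood complexes}, Selecta Math. 19 (2013); arXiv:1209.3509.
\bibitem{Serganova} V. Serganova, \emph{Automorphisms of simple Lie superalgebras}, Math. USSR-Izv. 24 (1985).
\bibitem{SSh} V. Serganova and A. Sherman, \emph{Splitting quasireductive supergroups and volumes of supergrassmannians}, preprint, 2022.
\bibitem{SSV} V. Serganova, A. Sherman and D. Vaintrob, \emph{Sylow theorems for supergroups}, arXiv:2404.11077.
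\bibitem{SV} V. Serganova and D. Vaintrob, \emph{Localization for CS manifolds and volume of homogeneous superspaces}, arXiv:2212.07503.
\end{thebibliography}

\end{document}
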